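\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\ph}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\Gt}{\widetilde G}

\title{\textbf{The critical velocity of kink--antikink collisions in conventional and shifted periodic $\ph^{2N+2}$ models}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study kink--antikink collisions in a hierarchy of $\ph^{2N+2}$ field theories with vacua $-1,0,1$, and in their shifted periodic extensions. The members $N=3$ and $N=4$ are $\ph^8$ and $\ph^{10}$ models whose critical velocities were recently estimated by simulation.

For the vacuum ordering $(0,1,0)$ we determine the critical velocity at large order from the full field equation. In both versions of the model we prove that
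\[
\frac{1-v_c}{1+v_c}=\frac{\log N-\log\log N+2-\log 2+o(1)}{N\log^2N},\qquad N\to\infty .
\]
Between a fixed velocity and this threshold, the pair annihilates completely and the field scatters to a free wave. Above the threshold, a region of the vacuum $-1$ forms and expands forever.

The threshold is the blow-up condition for an explicit solution of Liouville's equation. We also prove $v_c<1$ for every $N\ge2$. For the shifted periodic models, including $\ph^8$ and $\ph^{10}$, this last statement holds for both orderings of the pair.
\end{abstract}

\section{Introduction}\label{sec:intro}

Kinks are finite-energy solutions of a scalar field equation in $(1+1)$ dimensions that join two different vacua. They are the simplest topological solitons, and they model domain walls in cosmology and condensed matter \cite{MS}. In a non-integrable theory a kink and an antikink may destroy each other or fly apart, depending on their velocity. The velocity above which they always escape is the critical velocity $v_c$.

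Most of what is known about $v_c$ comes from simulations. These cover the $\ph^4$ model \cite{CSW}, the $\ph^6$ model \cite{DMRS}, higher-order polynomial models \cite{CDD} and the periodic $\ph^4$ model \cite{MD}. Higher-order kinks are often asymmetric \cite{KCS}, and the outcome then depends on the order in which the vacua appear along the line.

Two studies are closest to the present one. Moloi \cite{Moloi} simulated shifted periodic $\ph^8$ and $\ph^{10}$ models in the ordering $(-1,0,-1)$ and reported $v_c\approx0.17$ and $v_c\approx 0.16$. That work asks how the order of the potential and the periodic extension affect the collision. Li and Long \cite{LL} simulated the potentials $\frac12\ph^2(1-\ph^{2n})^2$. In the ordering $(0,1,0)$ they observed complete decay into radiation below $v_c$ for $n\ge3$, and values of $v_c$ that rise towards the speed of light. They also noted that the equation becomes linear for $|\ph|<1$ as $n\to\infty$, and they fitted the radiation with Bessel functions. We use this observation.

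Analytical approaches include collective-coordinate reductions \cite{GH}, the free-passage approximation for fast walls \cite{GHLY}, and formal expansions around free passage \cite{ALY}. For the field equation itself there are theorems on pure multi-kink solutions in one time direction \cite{CJ,JKL} and on slow kink--kink collisions in the $\ph^6$ model \cite{Mou}. We know of no published proof that locates the critical velocity of a polynomial model.

The conventional potentials considered here are
\begin{equation}\label{eq:V}
V(\ph)=\tfrac12\ph^2(1-\ph^{2p})(1-\ph^{2q}),\qquad p=\lfloor N/2\rfloor,\quad q=\lceil N/2\rceil,\quad N\ge2 .
\end{equation}
The shifted periodic potential is the function of period $2$ that equals \eqref{eq:V} on $[-1,1]$. The case $N=2$ is the $\ph^6$ model. The cases $N=3,4$ are exactly the two models of \cite{Moloi}, and even $N$ gives the family of \cite{LL}.

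Our main objective is to prove the formula for $v_c$ in the abstract, together with the long-time behaviour on each side of it. The mechanism is as follows. After the impact the field is almost a free Klein--Gordon wave, and it swings from $+1$ to a value slightly above $-1$. The attraction of the vacuum $-1$ is then described by Liouville's equation. If the Liouville solution stays finite, the field turns back and disperses. If it blows up, the field reaches the narrow well at $-1$, and we show that this forces a permanent change of vacuum.

Section~\ref{sec:models} collects the properties of the models and proves a criterion for permanent escape. Section~\ref{sec:coll} sets up the collision and follows it through the impact. Section~\ref{sec:results} states and proves the two theorems and compares them with earlier work.

\section{Models and Analytical Method}\label{sec:models}

\subsection{The conventional and shifted periodic $\ph^{2N+2}$ models}

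The Lagrangian density $\frac12\ph_t^2-\frac12\ph_x^2-V(\ph)$ gives the field equation $\ph_{tt}-\ph_{xx}=-V'(\ph)$. In null coordinates it reads
\begin{equation}\label{eq:eom}
\ph_{ab}=-V'(\ph),\qquad a=\tfrac12(t-x),\quad b=\tfrac12(t+x).
\end{equation}
Throughout, $V$ is either version of the potential. It is nonnegative and $V''$ is locally Lipschitz. Hence finite-energy data of class $C^2\times C^1$ give global $C^2$ solutions.

The letters $c,C$ denote positive constants independent of $N$ and of the velocity; other dependence is shown by a subscript. The symbol $o(1)$ refers to $N\to\infty$, uniformly over the velocities considered. We write
\[
L=\log N,\qquad u=N(1+\ph),\qquad U(u)=V(-1+u/N).
\]

From \eqref{eq:V} we have
\begin{equation}\label{eq:Vb}
\begin{gathered}
|V^{(k)}|\le C_AN^k\quad(k\le3,\ |\ph|\le1+A/N),\\
V\le\tfrac12\ph^2\quad(|\ph|\le1),\qquad V\ge c\min(u^2,1)\quad(|\ph+1|\le\tfrac34).
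\end{gathered}
\end{equation}
In the periodic model the first bound holds for all $\ph$ (almost everywhere if $k=3$). In the conventional model, $V\le1$ implies $|\ph|\le1+C/N$.

As $N\to\infty$, $U$ converges locally in $C^1$ to $\frac12(1-e^{-u})^2$, or to $\frac12(1-e^{-|u|})^2$ in the periodic model. The only critical point of either limit is $u=0$. This gives the following alternative.
\begin{itemize}
\item[(M)] If $N\to\infty$, $u=o(N)$, $U(u)\le1$ and $U'(u)\to0$, then along a subsequence either $U(u)\to0$, or $|u|\to\infty$ and $U(u)\to\frac12$.
\end{itemize}

The nonlinear force $F(\ph)=\ph-V'(\ph)$ is odd. For $0\le y\le1$,
\[
F(y)=(p+1)y^{2p+1}(1-y^{2q})+(q+1)y^{2q+1}(1-y^{2p})+y^{2N+1}.
\]
In particular $F\le0$ on $[-1,0]$, and
\begin{align}
|F(\ph)|&\le(N+2)|\ph|^N\le(N+2)e^{-N(1-|\ph|)} &&(|\ph|\le1),\label{eq:Fup}\\
-F(\ph)&\ge(1-o(1))Ne^{-u}(1-e^{-u}) &&(1\le u\le L^3),\label{eq:Flow}\\
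1-2V(\ph)&\le2(1+\ph)+C\,\frac{1+V'(\ph)}N &&(1\le u\le N).\label{eq:plateau}
\end{align}
For \eqref{eq:plateau}, put $y=-\ph$. Then $1-2V\le2(1-y)+y^{2p+1}+y^{2q+1}$, while $1+V'(\ph)\ge F(y)\ge cN(y^{2p+1}+y^{2q+1})$.

The kink $H$ from $0$ to $1$ solves $H'=\sqrt{2V(H)}$. We normalise it by $e^{-y}H(y)\to1$ as $y\to-\infty$. Since $H(1-H^{2p})\le H'\le H(1-H^{2q})$, it lies between the functions $(1+e^{-2ny})^{-1/(2n)}$ with $n=p$ and $n=q$. With $H_\infty(y)=\min(e^y,1)$ it follows that
\begin{equation}\label{eq:H}
N|H-H_\infty|+|H'-H_\infty'|\le Ce^{-N|y|/2}.
\end{equation}

\subsection{Energy, momentum and the stress potential}

By \eqref{eq:eom}, the forms $\ph_b^2\,db-2V\,da$ and $\ph_a^2\,da-2V\,db$ are closed. For a finite-energy solution we may therefore define a function $G$, up to a constant, by
\begin{equation}\label{eq:G1}
G_a=-\int_{-\infty}^x\bigl(\tfrac12\ph_a^2+V\bigr)dx',\qquad G_b=-\int_x^\infty\bigl(\tfrac12\ph_b^2+V\bigr)dx'.
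\end{equation}
This is the analogue of the Airy stress function of plane elasticity. Its second derivatives are
\begin{equation}\label{eq:G2}
\begin{gathered}
G_{aa}=\ph_a^2,\qquad G_{bb}=\ph_b^2,\qquad G_{ab}=-2V,\\
G_{xx}=\tfrac12\ph_t^2+\tfrac12\ph_x^2+V,\qquad G_{tt}=\tfrac12\ph_t^2+\tfrac12\ph_x^2-V .
\end{gathered}
\end{equation}
Thus $G$ is nonincreasing and convex in each null variable separately, and $G_{xx}$ is the energy density.

We study $G$ at points where a polynomial touches it from above, a device borrowed from the theory of viscosity solutions \cite{CIL}. Squares, and the arguments of $G$, refer to the coordinates $(a,b)$ unless stated otherwise.

\begin{lemma}\label{lem:touch}
Let $Q$ be a quadratic polynomial with $Q_{xx}=E$, $Q_{tt}=\Pi$ and $Q_{tx}=0$, and put $\sigma=E+\Pi$. Suppose that the maximum of $G-Q$ over $z_0+[-2\ell,2\ell]^2$ is attained at $z_0$. Let $\langle\cdot\rangle$ denote the mean over $\Sigma=z_0+[-\ell,\ell]^2$. Then:
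\begin{enumerate}
\item[(i)] $-\Pi\le V(\ph(z_0))\le E$ and $\langle V\rangle\le E$;
\item[(ii)] $\operatorname{osc}_\Sigma\ph\le C\ell\sqrt\sigma$ and $|\langle V'\rangle|\le C\sqrt\sigma/\ell$;
\item[(iii)] each constant-time segment in $\Sigma$ carries energy at most $C(E+\sigma)\ell$;
\item[(iv)] if $\ell\ge1/N$ and $E,\sigma\le1$, then $|U'(u(z_0))|\le C\sqrt\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $z_0=0$ and subtract from $G$ and $Q$ their first-order Taylor polynomials. Then $G\le Q=\frac\sigma2(a^2+b^2)+(\Pi-E)ab$. The inequalities $G_{xx}(0)\le E$ and $G_{tt}(0)\le\Pi$ give the first part of (i). Separate convexity gives $\sum_{\pm,\pm}G(\pm a,\pm b)\ge0$. Therefore
\begin{align*}
8\ell^2\langle V\rangle&=G(\ell,-\ell)+G(-\ell,\ell)-G(\ell,\ell)-G(-\ell,-\ell)\\
&\le2G(\ell,-\ell)+2G(-\ell,\ell)\le8E\ell^2 .
\end{align*}

The function $\widehat G=G-(\Pi-E)ab$ is separately convex and at most $4\sigma\ell^2$ on the larger square. By the four-point inequality it is at least $-12\sigma\ell^2$ there. Convexity then gives $|\nabla\widehat G|\le C\sigma\ell$ on $\Sigma$, which proves (iii). It also bounds $\int\ph_a^2\,da$ and $\int\ph_b^2\,db$ by $C\sigma\ell$ on null segments in $\Sigma$. The Cauchy--Schwarz inequality gives the oscillation bound, and integrating \eqref{eq:eom} over $\Sigma$ completes (ii). For (iv), use (ii) with $\ell=1/N$ and the bound on $V''$ in \eqref{eq:Vb}.
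\end{proof}

The next result reduces permanent escape to a condition at a finite time.

\begin{proposition}\label{prop:persist}
There is an absolute constant $\kappa>0$ with the following property for all $N\ge2$. Place the origin at any point, and normalise $G(0,0)=0$. Suppose that, for some $T$ with $1/(\kappa N)\le T\le1/\kappa$,
\[
G(T,T)\ge-\kappa^2T^2\qquad\text{and}\qquad|\ph+1|<\tfrac12\ \text{ at }\ a=b=T .
\]
Then $|\ph+1|<\frac12$ for all $t\ge2T$ and $|x|\le t/2$.
\end{proposition}

\begin{proof}
Put $P=\kappa^2T\le\kappa$, $R=t/2$, $\Gamma(R)=G(R,R)$, and
\[
R_j=2^jT,\qquad m_j=\frac{\Gamma(R_{j+1})-\Gamma(R_j)}{R_j},\qquad\theta_j=(P/R_j)^{1/16}=(\kappa^22^{-j})^{1/16}.
\]
We have $G\le0$ for $a,b\ge0$. Separate convexity therefore gives $\Gamma(2R)\ge4\Gamma(R)$, so $m_0\ge-3P$. We prove by induction that
\begin{equation}\label{eq:slopes}
m_j\ge m_{j-1}-3\theta_jP\qquad(j\ge1).
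\end{equation}
Take $\kappa$ so small that $\sum3\theta_j\le2$, and assume \eqref{eq:slopes} for indices below $j$. Then $\Gamma(R_i)\ge-5PR_i$ for $i\le j$, and hence $\Gamma(R)\ge-CPR$ for $T\le R\le4R_j$. Convexity and monotonicity give
\[
0\ge G_a(a,b)\ge G(a,b)/a\ge\Gamma(\max(a,b))/a,
\]
and likewise for $G_b$. Thus
\begin{equation}\label{eq:grad}
|\nabla G|\le CP\quad\text{on}\quad\mathcal W_j=\{T\le R\le R_{j+1},\ |x|\le R\}.
\end{equation}

Each constant-time section of $\mathcal W_j$ therefore has energy at most $C\kappa$ and contains a point where $V\le C\kappa^2$. If $|\ph+1|=\frac12$ somewhere on the section, then by \eqref{eq:Vb} the field sweeps an interval of length $\frac14$ on which $V\ge c$. This costs energy at least $\int\sqrt{2V}\,|\ph_x|\,dx\ge c$, which is impossible for small $\kappa$. By connectedness,
\begin{equation}\label{eq:inwell}
|\ph+1|<\tfrac12\quad\text{on }\mathcal W_j .
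\end{equation}

Suppose that \eqref{eq:slopes} fails at $j$, and write $\theta=\theta_j$. Let $l$ be the affine function that agrees with $\Gamma$ at $R_{j\pm1}$. Then
\[
\Gamma(R_j)-l(R_j)=\tfrac13R_j(m_{j-1}-m_j)>\theta PR_j .
\]
On $\mathcal W_j\cap\{R\ge R_{j-1}\}$ we compare $G$ with
\[
Q=l(R)+\theta^{17}(R-R_{j-1})(R_{j+1}-R)+K\theta^{15}x^2 .
\]
At $R=R_j$, $x=0$ we have $G-Q>\frac12\theta PR_j$. On the other hand, \eqref{eq:grad} gives
\[
G-Q\le CP\operatorname{dist}(R,\{R_{j\pm1}\})+CP|x|-K\theta^{15}x^2 .
\]
For a large absolute constant $K$, the last two terms sum to at most $\frac14\theta PR_j$. A maximum point $z_0$ of $G-Q$ therefore has $\operatorname{dist}(R,\{R_{j\pm1}\})\ge c\theta R_j$ and $|x|\le C\sqrt\theta R_j$.

Now centre the coordinates at $z_0$, multiply them by $N$, and multiply $G$ and $Q$ by $N^2$. Second derivatives are unchanged, and $u_{tt}-u_{xx}=-U'(u)$. Since $NR_j\ge\theta^{-8}$, the boundary of the region is now at distance at least $c\theta^{-7}$. Lemma~\ref{lem:touch}(iii) applies in these units with
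\[
\ell=\theta^{-5},\qquad E=2K\theta^{15},\qquad\Pi=-\tfrac12\theta^{17}.
\]
For $|t|\le\ell$, the energy in $|x|\le\ell$ is thus at most $C\theta^{10}$. By \eqref{eq:Vb} and \eqref{eq:inwell},
\[
\sup_{|x|\le\ell}u^2+\int_{-\ell}^\ell u^2\,dx\le C\theta^{10}.
\]
The field equation gives the virial identity
\[
G_{tt}=u_x^2+\tfrac14(\partial_t^2-\partial_x^2)u^2+\bigl(\tfrac12uU'-U\bigr),\qquad\bigl|\tfrac12uU'-U\bigr|\le C|u|^3 .
\]
Let $w=\theta^{-3}$. Choose a smooth $\chi(x)\ge0$ supported in $[-w,w]$, with integral $1$, $\chi\le C/w$ and $|\chi''|\le C/w^3$. Integration by parts yields
\[
\iint_{|t|\le\ell}(\ell-|t|)\chi\,G_{tt}\,dt\,dx\ge-C\theta^{10}w^{-1}\bigl(1+\ell^2w^{-2}+\ell^2\theta^5\bigr)\ge-C\theta^8 .
\]
The left side equals $\int\chi\,(G|_{t=\ell}+G|_{t=-\ell}-2G|_{t=0})\,dx$. Subtract the tangent plane at $z_0$. Then $G\le\frac12\Pi t^2+\frac12Ex^2$, and $G|_{t=0}\ge0$ because $G_{xx}\ge0$. The left side is therefore at most
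\[
\Pi\ell^2+Ew^2=-\tfrac12\theta^7+2K\theta^9 .
\]
This is a contradiction for small $\kappa$. Hence \eqref{eq:slopes} and \eqref{eq:inwell} hold for all $j$.
\end{proof}

\section{Analysis of Kink--Antikink Collisions}\label{sec:coll}

\subsection{The initial configuration}

For a velocity $v\in(0,1)$, put $\gamma=(1-v^2)^{-1/2}$ and
\[
\ep=\frac{1-v}{1+v},\qquad\lambda=\ep^{-1/2},\qquad\xi=\lambda a,\qquad\eta=\lambda b .
\]
A kink and an antikink in the ordering $(0,1,0)$ are described by the superposition
\begin{equation}\label{eq:S}
S=H_1+H_2-1,\qquad H_1=H(\gamma(x-vt)),\quad H_2=H(-\gamma(x+vt)).
\end{equation}
The arguments of $H_1$ and $H_2$ equal $-\xi+\ep\eta$ and $-\eta+\ep\xi$.

As in the simulations, the \emph{collision solution} $\ph$ has data $(S,S_t)$ at a time $t_{\rm in}\le0$. We also allow $t_{\rm in}=-\infty$. In that case $\ph$ is the solution constructed in the next lemma, which converges exponentially to $S$ as $t\to-\infty$ (compare \cite{CJ}). All our estimates are uniform in $t_{\rm in}$, and $\ph$ is even in $x$. From now on $\ep\le\ep_0$, where $\ep_0\le1/16$ is a small absolute constant.

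\begin{lemma}\label{lem:in}
For $t_{\rm in}\le t\le0$ we have $\ph=S+r$, where
\[
|\partial_{\xi,\eta}^kr|\le C\ep N^{k-1}W\quad(k=0,1,2),\qquad W=e^{N(\xi+\eta+\min(\xi,\eta))/12}.
\]
In particular $W=e^{-N\lambda|x|/24}$ at $t=0$.
\end{lemma}

\begin{proof}
The remainder must solve $r=-\ep\iint f\,d\xi\,d\eta$, where $f=V'(S+r)-V'(H_1)-V'(H_2)$. The integral is over the part of the backward light cone with $t\ge t_{\rm in}$. For $t\le0$, one of $H_1,H_2$ has argument at least $\frac12|\min(\xi,\eta)|$. Hence $\min_i(1-H_i)\le CW/N$ by \eqref{eq:H}.

For $|r|\le W/N$, \eqref{eq:Vb} now gives $|f|\le CNW$, and $f$ is $CN^2$-Lipschitz in $r$. The weight $W$ is the minimum of $e^{N(2\xi+\eta)/12}$ and $e^{N(\xi+2\eta)/12}$. So its integral is at most $72W/N^2$ over a backward cone and $12W/N$ over a backward null ray. For small $\ep_0$ the equation is therefore a contraction on $\{|r|\le W/N\}$, and the cases $k=0,1$ follow.

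Finally, $H'\le C\min(1,N(1-H))$ and \eqref{eq:Vb} give $|\partial_{\xi,\eta}f|\le CN^2W$. This proves the case $k=2$.
\end{proof}

\subsection{The free wave after the impact}

Let $\Phi$ solve $\Phi_{tt}-\Phi_{xx}+\Phi=0$ for $t\ge0$, with data $(e^{-\gamma|x|},-\gamma ve^{-\gamma|x|})$. These are the data of \eqref{eq:S} with $H_\infty$ in place of $H$. Then $\Phi=e^{-\xi+\ep\eta}$ for $\eta\le0$, and symmetrically for $\xi\le0$. In the quadrant $\xi,\eta\ge0$ it solves
\[
\Phi_{\xi\eta}=-\ep\Phi,\qquad\Phi|_{\eta=0}=e^{-\xi},\qquad\Phi|_{\xi=0}=e^{-\eta}.
\]

\begin{lemma}\label{lem:free}
For $t\ge0$ we have $1-\Phi\ge c\min(1,|\xi|+|\eta|)$. For $\xi,\eta\ge0$,
\begin{gather}
c\bigl(e^{-\xi}+e^{-\eta}+\min\{1,\ep(1+\xi+\eta)\}\bigr)\le1+\Phi\le e^{-\xi}+e^{-\eta}+\ep\xi\eta,\label{eq:Phib}\\
1+\Phi=e^{-\xi}(1+\ep\eta)+e^{-\eta}(1+\ep\xi)+\ep(\xi\eta-\xi-\eta)+O(\ep^2\xi^2\eta^2).\label{eq:Phie}
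\end{gather}
\end{lemma}

\begin{proof}
Outside the quadrant the claim follows from the explicit formula. Put $J(s)=J_0(2\sqrt s)$. The Bessel function satisfies $-\frac12\le J(s)\le1-\frac12\min(s,1)$ for $s\ge0$.

In the quadrant, $(1+\partial_\xi)(1+\partial_\eta)\Phi$ solves the same equation as $\Phi$ and equals $-(1+\ep)$ on both axes. It is therefore $-(1+\ep)J(\ep\xi\eta)$. Integrating gives
\[
\Phi=e^{-\xi-\eta}-(1+\ep)\int J(\ep\xi'\eta')\,dm,\qquad dm=e^{\xi'-\xi}e^{\eta'-\eta}d\xi'd\eta'\ \text{ on }[0,\xi]\times[0,\eta].
\]
The mass of $m$ is $(1-e^{-\xi})(1-e^{-\eta})$. Hence $1-\Phi\ge\frac14(1-e^{-\xi-\eta})$, and
\[
1+\Phi=e^{-\xi}+e^{-\eta}+\int\bigl(1-(1+\ep)J(\ep\xi'\eta')\bigr)dm .
\]
The integrand is at least $\frac14\min(\ep\xi'\eta',1)-\ep\mathbf 1_{\{\xi'\eta'<4\}}$. If $\xi'\eta'<4$ then $\xi'<2$ or $\eta'<2$, so this set has mass at most $e^2(e^{-\xi}+e^{-\eta})$. Since $\ep\le1/16$,
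\[
1+\Phi\ge\tfrac12(e^{-\xi}+e^{-\eta})+\tfrac14\int\min(\ep\xi'\eta',1)\,dm .
\]
For the lower bound in \eqref{eq:Phib}, the first term suffices if $\min(\xi,\eta)\le2$. Otherwise restrict the integral to $[\xi-1,\xi]\times[\eta-1,\eta]$. In particular $|\Phi|\le1$. The remaining claims follow by iterating $\Phi=e^{-\xi}+e^{-\eta}-1-\ep\int_0^\xi\!\int_0^\eta\Phi$.
\end{proof}

Let $\Phi+D$ be the free Klein--Gordon wave with the true data of $\ph$ at $t=0$. By \eqref{eq:H} and Lemma~\ref{lem:in}, the data $(D_0,D_1)$ of $D$ satisfy
\[
N|D_0|+\lambda^{-1}(|D_0'|+|D_1|)\le Ce^{-cN\lambda|x|},\qquad\Bigl|\int D_1\,dx\Bigr|\le C\ep/N .
\]
The second bound uses $\int(H'-H_\infty')=0$. It follows that
\begin{equation}\label{eq:D}
|D|\le C/N\quad(t\ge0),\qquad|D|\le C(e^{-cN}+t^2)/N\quad(\xi,\eta\ge1).
\end{equation}
Indeed, $D_1$ contributes at most $\|D_1\|_1$, and $D_0$ contributes at most $C\|\widehat D_0\|_1\le C(\|D_0\|_2\|D_0'\|_2)^{1/2}$. For the second estimate use $t\ge2\sqrt\ep$ and Riemann's formula
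\[
D=\frac{D_0(x-t)+D_0(x+t)}2+\frac12\int_{x-t}^{x+t}\Bigl(J_0(s)D_1(y)-t\frac{J_1(s)}sD_0(y)\Bigr)dy,
\]
in which $s^2=t^2-(x-y)^2$, $|J_0(s)-1|\le t^2/4$ and $|J_1(s)/s|\le\frac12$.

\subsection{The nonlinear correction}

In this subsection $N$ is large. Let $\Delta(z)$ be the part of the backward light cone of $z$ with $t\ge0$. Duhamel's formula is
\begin{equation}\label{eq:duh}
\ph=\Phi+D+\iint_{\Delta(z)}J\bigl((a-a')(b-b')\bigr)F(\ph)\,da'db' .
\end{equation}
Consequently
\[
N|\ph-\Phi-D|\le I(z):=N\iint_{\Delta(z)}|F(\ph)|\,da\,db .
\]
The function $I$ is continuous and nondecreasing in $a$ and $b$. Define
\[
\xi_1=L-2\log L,\qquad Z=\{\xi,\eta\ge\xi_1,\ \ep(1+\xi+\eta)\le L^2/N\},\qquad T_N=e^{L^{3/2}}.
\]
Note that $e^{-\xi_1}=L^2/N$. The next lemma shows that, after the impact, the nonlinearity matters only in $Z$.

\begin{lemma}\label{lem:I}
Fix $A$. If $z$ has $t\le T_N$ and $I(z)\le A$, then
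\[
I(z)\le C\ep+o(1)+N\iint_{\Delta(z)\cap Z}|F(\ph)|\,da\,db,
\]
with $C$ independent of $A$. Moreover, $|F(\ph)|\le e^{-cL^2}$ at the points of $\Delta(z)\setminus Z$ with $|\xi|+|\eta|\ge1$. In particular, $I\le C\ep+o(1)$ wherever $t\le T_N$ and $\min(\xi,\eta)\le\xi_1$.
\end{lemma}

\begin{proof}
In the slab $0\le\xi+\eta\le1$, Lemma~\ref{lem:free} gives $1-|\Phi|\ge c\min(1,|\xi|+|\eta|)$. As long as $I\le1$, the estimates \eqref{eq:Vb}, \eqref{eq:Fup} and \eqref{eq:D} give
\[
|F(\ph)|\le CNe^{-cN\min(1,|\xi|+|\eta|)}.
\]
Since $da\,db=\ep\,d\xi\,d\eta$, this implies $I\le C\ep\le\frac12$. By continuity these bounds hold in the whole slab. Its contribution to $I(z)$ is at most $C\ep+CN^2e^{-cN}T_N^2$.

Outside the slab and outside $Z$, Lemma~\ref{lem:free} gives $1-|\Phi|\ge cL^2/N$. Since $|\ph-\Phi|\le(A+C)/N$, we get $|F|\le e^{-cL^2}$ there. This region contributes at most $Ne^{-cL^2}T_N^2=o(1)$. The last assertion follows by continuity, because $\Delta(z)\cap Z$ then has measure zero.
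\end{proof}

In $Z$ we use the variables
\[
X=\xi-L,\qquad Y=\eta-L,\qquad\mu=N\ep,\qquad\Lambda=N^2\ep .
\]
On $Z\cap\{\xi+\eta\le2L^3\}$ we have $t=o(1)$, and \eqref{eq:Phie} and \eqref{eq:D} give
\begin{equation}\label{eq:u0}
N(1+\Phi+D)=u_0+o(1),\qquad u_0:=e^{-X}+e^{-Y}+\mu(\xi\eta-\xi-\eta).
\end{equation}
The strength of the attraction to the vacuum $-1$ is the density $\nu_\mu=\Lambda e^{-u_0}$. Define
\begin{equation}\label{eq:thr}
\ep_N(s)=\frac{L-\log L+2-\log2+s}{NL^2},\qquad g(X)=e^{-X-e^{-X}},
\end{equation}
and note that $\int_{\mathbb R}g=1$. We have
\[
\xi\eta-\xi-\eta=L^2-2L+(L-1)(X+Y)+XY .
\]
If $\mu=N\ep_N(s)$ with $s$ fixed, then $\mu L\to1$ and $\mu(L^2-2L)=\log\frac N{2L}+s+o(1)$. Hence, for this $\mu$,
\begin{equation}\label{eq:nuloc}
\nu_\mu\to2e^{-s}g(X)g(Y)\quad\text{locally uniformly.}
\end{equation}
For $X,Y\ge-2\log L$ we have $XY\ge-2(|X|+|Y|)\log L$. On this whole quadrant, therefore,
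\begin{equation}\label{eq:nuup}
\nu_\mu\le(2e^{-s}+o(1))\,g_N(X)g_N(Y),\qquad g_N(X)=g(X)e^{o(1)|X|},\qquad\int_{\mathbb R}g_N\to1 .
\end{equation}

These product densities allow a comparison with Liouville's explicit solution \cite{Liou}.

\begin{lemma}\label{lem:liou}
Let $\omega(X,Y)$ and $f_1(X),f_2(Y)\ge0$ be continuous on a closed rectangle. Take all integrals from its lower left corner, put $A_i=\int f_i$, and let $k\in\mathbb R$.
\begin{enumerate}
\item[(i)] If $\omega\le k+2\iint f_1f_2e^\omega$ and $e^kA_1A_2<1$, then $\omega\le k-2\log(1-e^kA_1A_2)$.
\item[(ii)] If $\omega\ge k+2\iint f_1f_2e^\omega$, then $e^kA_1A_2<1$ on the whole rectangle.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $k-2\log(1-e^kA_1A_2)$ solves the corresponding integral equation wherever $e^kA_1A_2<1$. The right side of that equation increases with $\omega$. By Gronwall's inequality, subsolutions lie below this solution and supersolutions lie above it. This proves (i). It also proves (ii), because $\omega$ is bounded.
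\end{proof}

\section{Results and Discussion}\label{sec:results}

We say that the pair \emph{annihilates} if $\|\ph(t)\|_\infty=O(t^{-1/2})$ and $(\ph,\ph_t)$ approaches a solution of the free Klein--Gordon equation in $H^1\times L^2$ as $t\to\infty$.

We say that the pair \emph{escapes} if, for all large $t$,
\begin{equation}\label{eq:esc}
|\ph+1|<\tfrac12\quad\text{on}\quad|x|\le t/3 .
\end{equation}
Since $\ph\to0$ as $|x|\to\infty$, two layers joining the vacua $0$ and $-1$ then recede in opposite directions forever. The two outcomes exclude each other. The critical velocity $v_c(N)$ is the infimum of those $v$ for which every velocity in $(v,1)$ leads to escape.

\begin{theorem}\label{thm:main}
There is an absolute constant $\ep_0>0$ with the following property. Let $\delta>0$ and $N\ge N_0(\delta)$. In both the conventional and the shifted periodic model, the collision \eqref{eq:S} with $\ep=(1-v)/(1+v)$ behaves as follows.
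\begin{enumerate}
\item[(a)] If $\ep_N(\delta)\le\ep\le\ep_0$, the pair annihilates. Moreover, $|\ph-\Phi|\le C_\delta/N$ for all $x$ and all $t\ge0$.
\item[(b)] If $0<\ep\le\ep_N(-\delta)$, the pair escapes.
\end{enumerate}
Consequently,
\begin{equation}\label{eq:vc}
\frac{1-v_c(N)}{1+v_c(N)}=\frac{\log N-\log\log N+2-\log2+o(1)}{N\log^2N}.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:fast}
There is an absolute constant $c_0>0$ such that, for every $N\ge2$ and in both models, the pair escapes whenever $\ep\le\ep_0$ and $N\sqrt\ep\log(1/\ep)\le c_0$.

In the shifted periodic model, the ordering $(-1,0,-1)$ also leads to escape for all $v$ sufficiently close to $1$, depending on $N$. In that case \eqref{eq:esc} holds with $\ph+2$ in place of $\ph+1$.
\end{theorem}

\subsection{Annihilation below the threshold}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Put $A=2-2\log(1-e^{-\delta})$. We first show that $I<A$ for $t\le T_N$. By continuity it suffices to improve the bound $I(z)\le A$. If $\Delta(z)$ misses $Z$, Lemma~\ref{lem:I} does this.

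Otherwise $\ep\le L^2/N$. Since $\ep\ge1/(2NL)$, we also have $\xi+\eta\le2L^3$ on $Z$, so \eqref{eq:u0} applies there. On $\Delta(z)\cap Z$ we obtain $|u-u_0|\le I+o(1)$ and $L/3\le u_0\le CL^5$. In particular $-1<\ph<0$ on this set. By \eqref{eq:Fup} and Lemma~\ref{lem:I},
\[
I\le o(1)+(1+o(1))\iint\nu_\mu e^I\,dX\,dY
\]
on the rectangle $\Delta(z)\cap\{\xi,\eta\ge\xi_1\}$.

On this rectangle $\nu_\mu$ decreases in $\mu$ for $\mu\ge2/L^2$. So \eqref{eq:nuup} with $s=\delta$ holds for all the velocities considered. Lemma~\ref{lem:liou}(i) now gives $I(z)\le-2\log(1-e^{-\delta})+o(1)<A$. Hence
\begin{equation}\label{eq:close}
|\ph-\Phi-D|\le A/N\qquad(0\le t\le T_N).
\end{equation}

For later times we use the standard dispersive estimate for free Klein--Gordon waves $h$ on the line (see, for example, \cite{Bre}):
\begin{equation}\label{eq:disp}
\|h(t)\|_\infty\le C(1+t)^{-1/2}\bigl(\|h(0)\|_{W^{2,1}}+\|h_t(0)\|_{W^{1,1}}\bigr).
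\end{equation}
Since $\lambda\le N$, Lemma~\ref{lem:in} bounds these norms of the data of $\ph$ at $t=0$, and its energy, by $N^C$. Thus $\|\ph(t)\|_{H^1}\le N^C(1+t)$. Also $|\Phi+D|\le1/N$ for $t\ge N^K$, with $K$ an absolute constant. As long as $|\ph|\le1+C_\delta/N$,
\[
\|F(\ph)\|_{W^{1,1}}\le C_\delta N^2\|\ph\|_\infty^{N-2}\|\ph\|_{H^1}^2 .
\]
We claim that, for all $t\ge0$,
\begin{equation}\label{eq:Fdec}
\|F(\ph(t))\|_{W^{1,1}}\le N^C(1+t)^{-2}.
\end{equation}
For $t\le N^K$ this follows from \eqref{eq:close}. For $N^K\le t\le T_N$ it holds because $\|\ph\|_\infty\le\frac12$ and $2^{-N}T_N^4\to0$. For $t\ge T_N$ it holds as long as $\|\ph(t)\|_\infty\le t^{-1/4}$.

Conversely, suppose that \eqref{eq:Fdec} holds on $[0,t]$. Then \eqref{eq:disp} and Duhamel's formula give $\|\ph(t)\|_\infty\le N^C(1+t)^{-1/2}$. For $t\ge T_N$ this is less than $\frac12t^{-1/4}$, so \eqref{eq:Fdec} holds for all times by continuity.

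This proves the decay. Together with \eqref{eq:D} and \eqref{eq:close}, it also proves the bound on $\ph-\Phi$. Finally, \eqref{eq:Fdec} gives $F(\ph)\in L^1_tL^2_x$, which implies scattering in $H^1\times L^2$.
\end{proof}

\subsection{Escape at ultrarelativistic velocities}

Here we justify the free-passage approximation of \cite{GHLY} for a short time and then apply Proposition~\ref{prop:persist}.

\begin{proof}[Proof of Theorem~\ref{thm:fast}]
Put $\xi_*=\log(1/\ep)$, $\alpha=N\sqrt\ep\,\xi_*\le c_0$ and $T=1/(\kappa N)$. Let $\ph_{\rm f}$ solve the massless wave equation with the data of $\ph$ at $t=0$. By d'Alembert's formula and Lemma~\ref{lem:in},
\[
\ph_{\rm f}=H(-(1+\ep)\xi)+H(-(1+\ep)\eta)-1+O(\ep).
\]
Where $|\xi|,|\eta|\ge\xi_*$, this is within $C\ep$ of a vacuum, so $|V'(\ph_{\rm f})|\le CN^2\ep$. Elsewhere $|V'(\ph_{\rm f})|\le CN$. For $0\le t\le4T$ it follows that
\[
\iint_{\Delta(z)}|V'(\ph_{\rm f})|\,da\,db\le C(N\sqrt\ep\,\xi_*T+N^2\ep T^2)\le C_\kappa\alpha/N .
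\]
As long as $|\ph-\ph_{\rm f}|\le1/N$, the relevant Lipschitz constant of $V'$ is $CN^2$. Gronwall's inequality then costs a factor $\cosh(CNt)\le C_\kappa$. For small $c_0$ we conclude that $|\ph-\ph_{\rm f}|\le C_\kappa\alpha/N$ for $0\le t\le4T$.

Move the origin to the point $\xi=\eta=\xi_*$. On the square $[0,T]^2$ we then have $|\ph+1|\le C_\kappa\alpha/N$ and $V\le C_\kappa\alpha^2$. To estimate $G_b(0,0)$, follow the line $b=0$ back to the time of impact. There \eqref{eq:G1}, \eqref{eq:H} and Lemma~\ref{lem:in} give $|G_b|\le C\lambda\ep^2$. The segment has $a$-length $2\sqrt\ep\,\xi_*$, and $|G_{ab}|\le C$ on it. Hence $|G_a(0,0)|=|G_b(0,0)|\le C\alpha/N$. By convexity along the two axes,
\[
-G(T,T)\le2T|G_b(0,0)|+\iint_{[0,T]^2}2V\,da\,db\le C_\kappa\alpha T^2 .
\]
For small $c_0$, Proposition~\ref{prop:persist} applies and gives \eqref{eq:esc}.

For the ordering $(-1,0,-1)$, the superposition is $-H(-\gamma(x-vt))-H(\gamma(x+vt))$. Fix $N$ and let all constants depend on it. Both tails of $H$ are $O(e^{-|y|})$, so the proof of Lemma~\ref{lem:in} applies with $N$ replaced by $2$ in the weight $W$. Free passage now takes the field to $-2$, which is a nondegenerate vacuum of the periodic potential. The proof of Proposition~\ref{prop:persist} uses only the first and last bounds in \eqref{eq:Vb}. These hold around $-2$ with constants depending on $N$. The argument above therefore applies with $-2$ in place of $-1$.
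\end{proof}

\subsection{Escape above the threshold}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
If $\Lambda\le N^{-1/6}$, Theorem~\ref{thm:fast} applies for large $N$. We may therefore assume
\[
\Lambda\ge N^{-1/6},\qquad\ep\le\ep_N(-\delta)\le\frac1{NL}.
\]
In particular $\sqrt{NL}\le\lambda\le N^{13/12}$. We show that the field reaches the well at $-1$, and that this leaves a small deficit of potential energy below the barrier height $\frac12$. We then show that the deficit grows until Proposition~\ref{prop:persist} applies.

\medskip\noindent\emph{Step 1: the field reaches the well.}
Let $B=\{\xi_1\le\xi,\eta\le2L\}$, which is contained in $Z$. For $z\in B$, Lemma~\ref{lem:I} shows that $\Delta(z)\setminus B$ contributes $o(1/N)$ to \eqref{eq:duh}. On $B$ the kernel in \eqref{eq:duh} is $1+o(1)$. On the two past edges of $B$ we have $u=u_0+o(1)\ge L^2/2$.

As long as $u\ge1$ on $\Delta(z)\cap B$, continuity and the sign of $F$ give $u\le u_0+o(1)\le3L^2$. By \eqref{eq:Flow},
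\begin{equation}\label{eq:uup}
u\le u_0+o(1)-(1-o(1))\Lambda\iint_{\Delta(z)\cap B}e^{-u}(1-e^{-u})\,dX\,dY .
\end{equation}

Suppose that $u\ge1$ on all of $B$. If $\mu\le L^{-3}$, then $u_0=o(1)$ at $\xi=\eta=2L$, which contradicts \eqref{eq:uup}. So let $L^{-3}\le\mu\le N\ep_N(-\delta)$. The function $\log\nu_\mu$ is concave in $\mu$, and $\nu_\mu\to\infty$ locally uniformly at $\mu=L^{-3}$. By \eqref{eq:nuloc}, therefore, $\nu_\mu\ge(2e^\delta-o(1))g(X)g(Y)$ locally uniformly.

Fix $1<\beta<\beta'<e^\delta$ and $M$ such that $\beta(\int_{-M}^Mg)^2>1$. For $X,Y\in[-M,M+1]$, let $\omega$ be the term subtracted in \eqref{eq:uup}, with the integral restricted to $[-M,X]\times[-M,Y]$. Define $\tilde u$ by $\Lambda e^{-\tilde u}=2\beta'g(X)g(Y)$. Then $1\le u\le\tilde u-\omega$ for large $N$. Since $e^{-u}(1-e^{-u})$ decreases for $u\ge1$,
\[
\omega_{XY}\ge2\beta g(X)g(Y)e^\omega(1-e^{\omega-\tilde u}).
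\]
The last factor is at least $\frac12$. Apply Lemma~\ref{lem:liou}(ii) for $X,Y\in[M,M+1]$, with $k=\omega(M,M)$. It bounds $\omega(M,M)$ independently of $N$. Since $\omega$ is monotone and $\tilde u\to\infty$, the last factor is in fact $1-o(1)$ for $X,Y\in[-M,M]$. A second use of Lemma~\ref{lem:liou}(ii) gives $\beta(\int_{-M}^Mg)^2\le1+o(1)$, a contradiction.

Let $\xi_2$ be the largest number such that $u\ge1$ on $B\cap\{\xi\le\xi_2\}$. Then $u=1$ at some point $(\xi_2,\eta')$ of $B$. If $\Lambda\ge L^9$, put $\eta_2=\eta'$. If $\Lambda<L^9$, put $\eta_2=2L$. In the latter case $\mu L^2=o(1)$, so $u=L^2+e^{-Y}+o(1)$ on the edge $\xi=\xi_1$. Also $u_{\xi\eta}=-\mu V'\le\mu$ on $B\cap\{\xi\le\xi_2\}$. Integrating this inequality gives $u(\xi_2,2L)\le1+o(1)$. In both cases the point $z_2=(\xi_2,\eta_2)$ satisfies
\begin{equation}\label{eq:hit}
u(z_2)\le2,\qquad-1<\ph<0\ \text{ on }\Delta(z_2)\cap B .
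\end{equation}

\medskip\noindent\emph{Step 2: the stress potential on the edges.}
Move the origin of $(a,b)$ to the point $\xi=\eta=\xi_1$, so that $\eta=\xi_1+\lambda b$. Put $\tau=L/\sqrt N$, so that $e^{-\xi_1}=\tau^2$. On the edge $a=0$, $0\le b\le1$, we claim that
\begin{equation}\label{eq:edge}
0<1+\ph\le C(\tau^2+\tau b),\qquad|\ph_b|\le C(\lambda\tau^2e^{-\lambda b}+\tau).
\end{equation}
The first bound follows from \eqref{eq:Phib}, \eqref{eq:D} and Lemma~\ref{lem:I}. For the second, integrate \eqref{eq:eom} along a line $b=\mathrm{const}$ from the time of impact, where $|\ph_b|\le C\lambda e^{-\eta}$. On this line $|V'|+V\le C(|\Phi|+1/N)$ by Lemma~\ref{lem:I}. The part with $\xi\le0$ has bounded $a$-length, and $|\Phi|\le\tau^2$ on it. The rest has $a$-length $\sqrt\ep\,\xi_1\le\tau$. This proves \eqref{eq:edge}.

Integrating $G_{ab}=-2V$ along the line $b=\tau$ in the same way gives $P_0:=-G_b(0,\tau)\le C\tau$. Normalise $G(0,0)=0$ and define
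\[
\Gt=G+P_0(a+b)+ab,\qquad\rho=\Gt_{ab}=1-2V,\qquad d(R)=\Gt(R,R)/R^2 .
\]
The function $\Gt$ is symmetric and separately convex, and $\Gt_b(0,b)=\int_\tau^b\ph_b^2\,db'$. Also $\rho\ge0$ on the edges. For $\tau\le R\le1$ and $0\le b\le R$, \eqref{eq:edge} therefore gives
\begin{equation}\label{eq:Gedge}
|\Gt(0,b)|\le C\tau^2R^2,\qquad\Gt_b(0,b)\ge-C(\lambda e^{-2\eta}+\tau^3),\qquad\Gt_a(0,b)\ge-C\lambda\tau^4 .
\end{equation}
Thus $d(R)$ is the mean of $\rho$ over $[0,R]^2$, up to an error $O(\tau^2)$. In particular $d(R)\le1+C\tau^2$.

A separately convex function lies below the bilinear interpolant of its corner values. Hence
\begin{equation}\label{eq:bilin}
\Gt\le d(R)\,ab+C\tau^2R^2\quad\text{on }[0,R]^2 .
\end{equation}
Finally, $\int_0^a\ph_a^2\,da'=\Gt_a(a,b)-\Gt_a(0,b)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:psi}
|1+\ph|\le C\tau R+\bigl[R(\Gt_a+C\lambda\tau^4)\bigr]^{1/2}\quad\text{on }[0,R]^2 .
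\end{equation}
Since $G_a\le0$, we have $\Gt_a\le CR$. So $1+\ph=o(1)$ on $[0,N^{-1/4}]^2$.

\medskip\noindent\emph{Step 3: the initial deficit satisfies $d(\tau)\ge N^{-2/3}$.}
Suppose not. Then $\Gt\le CN^{-2/3}\tau^2$ on $[0,\tau]^2$ by \eqref{eq:bilin}. The coordinates $(a_2,b_2)$ of $z_2$ are at most $2\sqrt\ep\,L=o(\tau)$. By \eqref{eq:hit}, $\rho\ge0$ on $[0,a_2]\times[0,b_2]$, so $\Gt(z_2)\ge-C\tau^4$. Convexity now gives
\[
\Gt_a(z_2),\ \Gt_b(z_2)\le CN^{-2/3}\tau=CLN^{-7/6}.
\]
On the segment $b=b_2$, $0\le a\le a_2$, the bounds \eqref{eq:Gedge} then yield
\[
N\!\int\rho\,da\le C(LN^{-1/6}+N\lambda e^{-2\eta_2}),\qquad N\!\int\ph_a^2\,da\le C(LN^{-1/6}+L^4\Lambda^{-1/2}).
\]
If $\Lambda\ge L^9$, both right sides tend to zero, because $N\lambda e^{-2\eta_2}\le N\lambda\tau^4=L^4\Lambda^{-1/2}$. If $\Lambda<L^9$, then $\eta_2=2L$, and their product is at most $CL^5N^{-1/12}$. In both cases the product tends to zero.

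However, $u$ crosses the interval $[2,3]$ along this segment, and $\rho\ge c$ while it does so. The product is therefore at least $(N\int\sqrt\rho\,|\ph_a|\,da)^2\ge c$. This is a contradiction.

\medskip\noindent\emph{Step 4: a small deficit grows quickly.}
We claim that there is an absolute constant $d_*\in(0,1)$ such that, for large $N$ and $\tau\le R\le\frac12$,
\begin{equation}\label{eq:grow}
N^{-2/3}(R/\tau)^4\le d(R)\le d_*\quad\Longrightarrow\quad d(2R)>16\,d(R).
\end{equation}
Write $d=d(R)$ and suppose that $d(2R)\le16d$. By \eqref{eq:bilin}, $\Gt\le16d\,ab+o(dR^2)$ on $[0,2R]^2$. Let $z_0$ maximise $\Gt-\widetilde Q$ on this square, where
\[
\widetilde Q=d\bigl[K(a+b-2R)^2-\tfrac18(b-a)^2\bigr],\qquad K=10^8 .
\]
The value of $\Gt-\widetilde Q$ at $(R,R)$ is $dR^2$. So at $z_0$ we have
\[
16ab\ge\tfrac13R^2+K(a+b-2R)^2 .
\]
Hence $a,b\ge R/96$ and $|a+b-2R|\le R/1250$. Thus $z_0$ is at distance at least $R/200$ from the sides of the square.

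At $z_0$ we have $\Gt_a=\widetilde Q_a=O(dR)$. The lower bound on $d$ in \eqref{eq:grow} gives
\[
\frac{\tau R}d\le\frac{R^2}d\le L^2N^{-1/3},\qquad\frac{\lambda\tau^4R}{d^2}\le L^5N^{-1/12}.
\]
So \eqref{eq:psi} shows that $1+\ph(z_0)=o(d)$.

Since $ab=(t^2-x^2)/4$, Lemma~\ref{lem:touch} applies to $G$ at $z_0$ with
\[
E=\tfrac12-\tfrac d4,\qquad\Pi=-\tfrac12+2Kd,\qquad\sigma\le2Kd,\qquad\ell=\frac M{N\sqrt d}.
\]
Here $M$ is a large constant, and $\ell=o(R)$. Parts (i) and (iv) give $U=\frac12+O(d)$ and $U'=O(\sqrt d)$ at $z_0$. By (M), $|u(z_0)|$ exceeds any prescribed constant once $d_*$ is small and $N$ is large. In the conventional model this means that $u(z_0)$ is large and positive. In the periodic model we may assume the same, by the symmetry $u\mapsto-u$.

Part (ii) gives $\operatorname{osc}_\Sigma u\le CM$. If $d_*$ is small in terms of $M$, then $u\ge1$ and $1+\ph=o(d)$ on $\Sigma$. Averaging \eqref{eq:plateau} over $\Sigma$ and using (i) and (ii), we obtain
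\[
\frac d2\le1-2\langle V\rangle\le o(d)+\frac CN+\frac{C\sqrt\sigma}{N\ell}\le o(d)+\frac{Cd}M .
\]
Choose first $M$ large, then $d_*$ small, then $N$ large. This gives a contradiction and proves \eqref{eq:grow}.

Starting from Step 3 and iterating \eqref{eq:grow}, we find a value $R=2^j\tau\le2\tau N^{1/6}\le N^{-3/10}$ with $d(R)>d_*$.

\medskip\noindent\emph{Step 5: the deficit saturates.}
By \eqref{eq:bilin}, $d(R)\le d(2R)+C\tau^2$. So $d_*-o(1)\le d(R)\le1+o(1)$ for all $R=2^j\tau$ in $[N^{-3/10},N^{-1/4}]$. There are at least $cL$ such values. Two consecutive ones, $R$ and $2R$, therefore satisfy $d(2R)\le d(R)+C/L$.

Put $\bar d=d(2R)$ and $\sigma=L^{-1/2}$. The function $\Gt-\bar d\,ab$ is at most $C\tau^2R^2$ on $[0,2R]^2$, and at least $-CR^2/L$ at the centre. Hence
\[
\Gt-\bar d\,ab-\tfrac\sigma2\bigl[(a-R)^2+(b-R)^2\bigr]
\]
attains its maximum over this square at a point $z_0=(R,R)+o(R)$.

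Apply Lemma~\ref{lem:touch} with $E=\frac12(1-\bar d+\sigma)$, $\Pi=\sigma-E$ and $\ell=1/N$. It gives $U=\frac12(1-\bar d)+o(1)$ and $U'=o(1)$ at $z_0$. Also $u(z_0)=o(N)$ by Step 2. The second case of (M) is excluded, because $\bar d\ge d_*-o(1)$. Therefore $\bar d\to1$, and so $d(R)\to1$.

It follows that $G(R,R)=(d(R)-1)R^2-2P_0R=o(R^2)$. Moreover, $1+\ph=o(1)$ at $(R,R)$. Proposition~\ref{prop:persist} with $T=R$ gives \eqref{eq:esc}.
\end{proof}

Since $\delta>0$ is arbitrary, parts (a) and (b) together give \eqref{eq:vc}.

\subsection{Comparative velocity analysis}

Formula \eqref{eq:vc} implies
\[
1-v_c\sim\frac2{N\log N},\qquad\gamma_c\sim\tfrac12\sqrt{N\log N}.
\]
The free-passage argument of Theorem~\ref{thm:fast} requires $\gamma$ of order $N\log N$. Escape therefore begins at much lower energy than that argument detects.

The conventional and shifted periodic potentials are very different beyond $\ph=-1$: one has a steep wall and the other has another barrier of finite height. Nevertheless, their critical velocities differ by only $o(1/(N\log^2N))$. The reason is that the outcome is decided while the field is still in $(-1,1)$, where the two potentials agree.

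Theorem~\ref{thm:main} also restricts resonance phenomena. Put $v_0=(1-\ep_0)/(1+\ep_0)$. For $v\ge v_0$, any escape window below $v_c$ lies within $o(1/(N\log^2N))$ of $v_c$. Between $v_0$ and that narrow band, no bion or oscillon survives the collision.

\subsection{Comparison with previous studies and summary of findings}

Li and Long \cite{LL} inferred from simulations that $v_c\to1$ and that slower pairs decay completely. Theorem~\ref{thm:main} proves the first statement and supplies its rate. It proves the second for large $N$ and $v\ge v_0$, outside the narrow band around $v_c$. Their simulations reach $N=16$, where our error terms are not small, so we claim no quantitative agreement with them. For example, they report $v_c=0.934$ and $0.987$ at $N=10$ and $16$, while \eqref{eq:vc} without its remainder gives $0.90$ and $0.95$.

For the shifted periodic $\ph^8$ and $\ph^{10}$ models of \cite{Moloi}, Theorem~\ref{thm:fast} proves that the high-velocity escape regime exists in both orderings and lasts for all time. The values $0.17$ and $0.16$ reported there concern the ordering $(-1,0,-1)$ at $N=3,4$. Our results neither confirm nor contradict them.

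In summary, we have determined the critical velocity of the $(0,1,0)$ collision to three asymptotic orders, with complete annihilation below it and permanent escape above it. The sharp result requires large $N$, and we have not computed $N_0$, $\ep_0$ or $c_0$. We have not treated velocities below $v_0$, nor shown that the outgoing layers converge to exact kinks. The sharp threshold for the ordering $(-1,0,-1)$ also remains open.

\end{document}
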